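\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cY}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\hmu}{\widehat\mu}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{\textsc{BBS space-time correlations and diffusion}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Box-Ball System (BBS) is the soliton cellular automaton of Takahashi and Satsuma. Ferrari and Gabrielli constructed invariant measures with independent geometric soliton components, which include the Bernoulli and Markov measures of every density below $1/2$. We describe the dynamics in these measures at the diffusive scale, when the excursions have all moments. The main result is a pointwise asymptotic formula for the space-time covariance of any two local functions. It is a sum of Gaussian peaks, one for each soliton size, with explicit speeds, widths and amplitudes; between the peaks the covariance decays faster than any power. The amplitudes have a term that alternates with the parity of the box, is of leading order, and is not seen by the hydrodynamic equations. We also prove that the Green-Kubo coefficient of the ball current is finite and given by the formula of De Nardis, Bernard and Doyon, that a domain wall develops the error function fronts predicted by Kuniba, Misguich and Pasquier, and that the normal modes converge to solutions of the stochastic equation proposed by Olla, Sasada and Suda.
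\end{abstract}

\section{Introduction}

In the \emph{Box-Ball System} (BBS) of Takahashi and Satsuma \cite{TS}, each integer is a box and $\eta\in\{0,1\}^\Z$ tells which boxes hold a ball. In one unit of time a carrier sweeps the line rightwards. It collects every ball it meets and, as long as it is loaded, leaves one ball in every empty box. The outcome is called $T\eta$. For instance,
\begin{align}
\eta&\qquad 0111001000100\nonumber\\
\text{load } J&\qquad 0123212100100\label{example}\\
T\eta&\qquad 0000110110010\nonumber
\end{align}
A configuration is made of conserved \emph{solitons}. An isolated $k$-soliton has speed $k$, and a collision with a $j$-soliton displaces it by $2(j\wedge k)$ boxes.

Ferrari, Nguyen, Rolla and Wang \cite{FNRW}, FNRW from now on, encode a configuration by its \emph{components} $\zeta_k(i)$, the number of $k$-solitons appended to the $i$-th $k$-slot, and show that $T$ translates each component. Ferrari and Gabrielli \cite{FG}, FG from now on, study the invariant measures $\mu_q$ for which the $\zeta_k(i)$ are independent Geometric$(1-q_k)$ variables, and prove that Bernoulli and Markov measures are of this kind. These measures play the role of generalized Gibbs ensembles. The basic dynamical question about them is how an observation at time $0$ is correlated with an observation at time $t$.

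Generalized hydrodynamics proposes an answer in two steps. At the Euler scale, $k$-solitons travel at an effective speed $v_k$. This was proved by FNRW, and Croydon and Sasada \cite{CS} derived the Euler equations for bounded soliton sizes. At the next order, collisions produce diffusion. The corresponding coefficients were predicted for general integrable systems by De Nardis, Bernard and Doyon \cite{DBD} and by Gopalakrishnan, Huse, Khemani and Vasseur \cite{GHKV}. For the BBS, Kuniba, Misguich and Pasquier computed the broadening of fronts \cite{KMP1} and the Drude weights \cite{KMP2} by the thermodynamic Bethe ansatz, and tested them numerically.

The rigorous results on the second step concern mostly tagged objects and integrated currents. Croydon, Kato, Sasada and Tsujimoto \cite{CKST} proved a central limit theorem for the current through a bond. Olla, Sasada and Suda \cite{OSS}, in the work closest to ours, showed that a tagged soliton converges to a Brownian motion, shared by distant solitons of the same size. They asked for the limit of the fluctuation fields and for the joint law of the motions of different sizes. For the Toda lattice, Aggarwal and Nicoletti \cite{AN} obtained the joint fluctuations of quasi-particles, and the two-point function at the Euler scale in the sense of distributions. Pointwise correlations and Green-Kubo coefficients have been computed in models with a constant scattering shift, such as hard rods \cite{LPS,Spohn} and Rule 54 \cite{KMPV}; for the diffusive fluctuation field of hard rods see Ferrari and Olla \cite{FO}.

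In this paper we obtain the diffusive description of the BBS. Theorem \ref{main}, the main result, gives the covariance of any two local functions, uniformly in space. For the occupation variables it reads
\begin{equation}\label{intro}
\Cov\big(T^t\eta(x),\eta(0)\big)=\sum_{k\ge1}\chi_k\Big(a_k^2+(-1)^{x+t}\one\{k\text{ odd}\}\Big)\frac{e^{-(x-v_kt)^2/2D_kt}}{\sqrt{2\pi D_kt}}+O(t^{-2/3+\vep}),
\end{equation}
with constants given in \eqref{constants}-\eqref{Dk}. The weights $\chi_ka_k^2$ are those found in \cite{KMP2}. The alternating term vanishes against smooth test functions, yet in the first peak it is the larger of the two, so that the covariance is negative at every other box. We have not found this term in the literature on the BBS. The theorem also shows that, for large times, the space-integrated covariance of arbitrary local functions is determined by their projections on single components (Corollary \ref{drude}).

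Theorem \ref{gk} computes the Green-Kubo coefficient of the ball current, in the Ces\`aro sense. It is a correction of relative order $1/t$ to the second moment of \eqref{intro} and needs its own argument. Theorem \ref{wall} gives the local law inside the fronts created by a domain wall, and Theorem \ref{field} answers the questions of \cite{OSS} for the normal modes. There is no restriction on the soliton sizes, and any density below $\frac12$ is allowed. We do not treat the diffusive correction for general slowly varying initial profiles, and we do not claim that the exponent $2/3$ is optimal.

The proofs start from an exact description of the solution. If $y_k$ is the label of the $k$-slot found at $(x,t)$, then the sequence $(y_k)$ is the unique solution of a second order difference equation in the soliton size $k$, where $x$ and $t$ enter only as boundary conditions. We call it a \emph{thread}. This is a microscopic version of the effective distances of \cite{CS}, and it plays the role of the scattering relation of \cite{AN}, without error term. The equation has a large group of symmetries. They turn any local change of the initial configuration into small changes of the lengths of long blocks of independent geometric variables, which can hardly be detected. This gives enough smoothness to pass from averaged to pointwise estimates by interpolation, as R\"ollin and Ross \cite{RR} do for local limit theorems.

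\smallskip

The plan is the following.

Section \ref{s2} is deterministic and constructs the threads.

Section \ref{s3} describes the measures $\mu_q$ in these coordinates and collects the estimates on random threads.

Section \ref{s4} states and proves Theorem \ref{main}, and deduces \eqref{intro}.

Section \ref{s5} contains the Green-Kubo formula, and Section \ref{s6} the fronts and the fluctuation fields.

\section{Slots, heights and threads}\label{s2}

In this Section we recover the FNRW decomposition by iterating a single operation, and use it to express the configuration seen from any space-time point. We write $\tau^x\eta(z)=\eta(x+z)$ and $\Delta y_k=y_{k+1}-2y_k+y_{k-1}$.

\paragraph{Records}
The load of the carrier satisfies
\begin{equation}\label{load}
J(x)=\max\{0,\,J(x-1)+2\eta(x)-1\}.
\end{equation}
Let $\cX$ be the set of $\eta$ for which \eqref{load} has a solution with $J(x-1)=J(x)=0$ for infinitely many $x$ of each sign. Such a solution is the minimal one, hence unique, and those $x$ are the \emph{records}. Then $T\eta(x)=\eta(x)+J(x-1)-J(x)$: records stay empty and the other boxes are flipped.

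\paragraph{Reduction}
Call $x$ a \emph{slot} of $\eta$ if $\eta(x)=\eta(x-1)$. Every record is a slot. If $s(i)$, $i\in\Z$, are the slots in increasing order, the \emph{reduction} of $\eta$ is $\sigma(i)=\eta(s(i))$. Since $\eta$ alternates on $[s(i),s(i+1))$, there are integers $z(i)\ge0$ such that
\begin{equation}\label{gap}
s(i+1)-s(i)=2z(i)+1+\one\{\sigma(i)\ne\sigma(i+1)\}.
\end{equation}
Conversely, any $\sigma,s,z$ satisfying \eqref{gap} come from a unique $\eta$, the \emph{expansion} of $\sigma$ along $s$. In \eqref{example}, $\sigma=0110000$ and $z=000101$. The reduction is the 1-skip map of Suda \cite{Suda}, and the next lemma is essentially contained in \cite{FNRW,Suda,OSS}. We include its short proof.

\begin{lemma}[One level]\label{one}
Let $\eta$ be the expansion of $\sigma$ along $s$. Then $\eta\in\cX$ if and only if $\sigma\in\cX$. In that case the records of $\eta$ are the $s(i)$ with $i$ a record of $\sigma$, and $T\eta$ is the expansion of $T\sigma$ along $s'(i)=s(i)+\one\{i\text{ is a record of }\sigma\}$, with the same $z$.
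\end{lemma}

\begin{proof}
The formula $J_\eta(x)=J_\sigma(i)+\eta(x)$, for $s(i)\le x<s(i+1)$, is a bijection between the solutions of \eqref{load} for $\sigma$ and for $\eta$. This gives the first two claims. Let $u,u',r$ be the indicators of the slots of $\eta$, the slots of $T\eta$ and the records of $\eta$. Checking the four values of $(r(x-1),r(x))$ gives
\[
u'(x)=u(x)-r(x)+r(x-1).
\]
So the slots of $T\eta$ are the $s'(i)$. The letter of $T\eta$ at $s'(i)$ is $0$ if $i$ is a record and $1-\sigma(i)$ otherwise, that is, $T\sigma(i)$. The same identity applied to $\sigma$ shows that \eqref{gap} holds for $T\sigma,s',z$.
\end{proof}

\paragraph{The state of a configuration}
For $\eta\in\cX$ let $\sigma^0=\eta$ and let $\sigma^k$ be the reduction of $\sigma^{k-1}$, where label $0$ goes to the last slot in $(-\infty,0]$. Let $-p_k$ be the position of that slot and $\zeta_k$ the sequence $z$ of \eqref{gap}. We call $(\zeta,p)$ the \emph{state} of $\eta$, the $p_k$ its \emph{phases}, and $k$ the \emph{level}. The boxes that survive $k$ reductions are the \emph{$k$-slots}. The origin is a $k$-slot when $p_1=\dots=p_k=0$, and a record when $p=0$. Also $\eta(0)\equiv\sum_kp_k$ mod 2.

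For $\ell\ge0$, the \emph{window} of range $\ell$ is
\[
W=\big(p,\ (\zeta_k(i):k\ge1,\ |i|\le\ell)\big).
\]
A reduction shortens every nonempty excursion (the word between two consecutive records), so $\sigma^k$ vanishes on $[-\ell,\ell+1]$ for large $k$. By downward induction, $W$ determines every $\sigma^k$ on that interval. Hence the state determines $\eta$. A function of $W$ is called an \emph{observable} of range $\ell$. Every local function is an observable, and so is $J(0)=\sum_{k\ge0}\sigma^k(0)$.

When $p=0$, $\zeta$ is the FNRW decomposition. Indeed, in \cite[\S2]{FG} an excursion is built, from large to small $k$, by inserting words $(1-a)^ka^k$ after $k$-slots with letter $a$. An insertion creates two boxes that start a run, the first of each half of the word, and does not change which old boxes start a run. So the reduction erases the first box of the head and of the tail of each soliton. It turns the construction from $(\zeta_k)_{k\ge1}$ into the construction from $(\zeta_{k+1})_{k\ge1}$.

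\paragraph{Admissible phases}
Let $(z_k)_{k\ge1}$ and $(p_k)_{k\ge1}$ be finitely supported integer sequences, with $z_k\ge0$. Put $\kappa_k=0$ for large $k$ and $\kappa_{k-1}=\one\{p_k<2z_k+\kappa_k\}$. We say that $p$ is \emph{admissible} for $z$ if
\begin{equation}\label{adm}
0\le p_k\le 2z_k+\kappa_k,\qquad k\ge1.
\end{equation}
Then $p_k=0$ above the support of $z$, so that
\begin{equation}\label{pbound}
\textstyle\sum_kkp_k\le3\sum_kk^2z_k .
\end{equation}
Given signs $s_j=\pm1$, let $Z_k$ be the sum of $\prod_{j>k}s_j^{p_j}$ over the admissible $(p_j)_{j>k}$, and $Z_k'$ the part of this sum with $\kappa_k=1$. Then $(Z_k,Z'_k)=(1,0)$ for large $k$, and summing over $p_k$,
\begin{equation}\label{count}
\begin{aligned}
Z'_{k-1}&=Z'_k+2z_kZ_k,& Z_{k-1}&=Z_k+Z'_{k-1}&&\text{if }s_k=1,\\
Z'_{k-1}&=Z'_k,& Z_{k-1}&=Z_k-Z'_k&&\text{if }s_k=-1.
\end{aligned}
\end{equation}
When all signs are $1$ we get $\Delta Z_k=2z_kZ_k$, and the number $Z=Z_0$ of admissible $p$ is at most $\prod_k(1+2kz_k)$.

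\paragraph{Heights and threads}
A \emph{height array} is a family $H=(H_k)_{k\ge1}$ of maps $\Z\to\Z$ with increments $H_k(i+1)-H_k(i)=2\zeta_k(i)\in2\Z_{\ge0}$, such that for each $C$, $H_k$ vanishes on $[-Ck,Ck]$ for all large $k$. We write $H[\zeta,p]$ for the array with $H_k(0)=-p_k$, and $H^{\le K}$ for $H$ with the levels above $K$ replaced by zero.

A \emph{thread} of $H$ at time $t\ge0$ is an integer sequence $(y_k)_{k\ge0}$ such that $y_k=b-kt$ for some $b$ and all large $k$, and
\begin{equation}\label{thread}
p_k:=\Delta y_k-H_k(y_k)\quad\text{is admissible for}\quad(\zeta_k(y_k))_{k\ge1}.
\end{equation}
We write $\theta_y\zeta=(\zeta_k(y_k+\cdot))_{k\ge1}$.

\begin{proposition}[Threads solve the BBS]\label{solve}
Let $H$ be a height array. For each $x\in\Z$ and $t\ge0$ there is exactly one thread $y(x,t)$ at time $t$ with $y_0=x$. Call $p(x,t)$ the sequence in \eqref{thread}. There is a configuration $\eta^H$ such that $T^t\eta^H\in\cX$ for all $t$ and
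\[
\text{the state of }\ \tau^xT^t\eta^H\ \text{ is }\ \big(\theta_{y(x,t)}\zeta,\ p(x,t)\big).
\]
Moreover $y_k(x,t)-y_k(x-1,t)=\one\{x\text{ is a $k$-slot of }T^t\eta^H\}$.
\end{proposition}

\begin{proof}
Assume first $H=H^{\le K}$. We construct $\sigma^k_t\in\cX$ and $Y^k_t:\Z\to\Z$ with $\sigma^k_{t+1}=T\sigma^k_t$ and
\[
Y^k_t(i)-Y^k_t(i-1)=\one\{i\text{ slot of }\sigma^k_t\},\qquad
Y^k_t(i)-Y^k_{t+1}(i)=\one\{i\text{ record of }\sigma^k_t\}.
\]
For $k\ge K$ take $\sigma^k_t\equiv0$ and $Y^k_t(i)=i-t$. Given level $k\ge1$, put $s^k_t(i)=2i-Y^k_t(i)+H_k(i)$. By the first relation, $\sigma^k_t,s^k_t,\zeta_k$ satisfy \eqref{gap}. Let $\sigma^{k-1}_t$ be the expansion and $Y^{k-1}_t(x)=\max\{i:s^k_t(i)\le x\}$. By the second relation, $s^k_{t+1}-s^k_t$ is the indicator of the records of $\sigma^k_t$. So Lemma \ref{one} gives the required properties at level $k-1$.

We claim that $y$ is a thread if and only if $y_{k+1}=Y^k_t(y_k)$ for all $k\ge0$. For large $k$ both conditions say $y_{k+1}=y_k-t$. Suppose $y_{k+1}=Y^k_t(y_k)$ and $\kappa_k=\one\{\sigma^k_t(y_k)\ne\sigma^k_t(y_k+1)\}$. Then $p_k=y_{k-1}-s^k_t(y_k)$, so by \eqref{gap}, condition \eqref{adm} at $k$ means $Y^{k-1}_t(y_{k-1})=y_k$. In that case $\kappa_{k-1}=0$ exactly when $y_{k-1}+1$ is a slot of $\sigma_t^{k-1}$. The claim follows by downward induction, and the proposition holds with $\eta^H=\sigma^0_0$.

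For general $H$, fix $t$ and $n$. If $K$ is large, $H_k$ vanishes at $b-kt$ and $b-kt+1$ for all $k>K$ and $|b|\le n$. A thread with such a $b$ has $y_k=b-kt$ for all $k\ge K$, so $H$ and $H^{\le K}$ have the same threads with $|b|\le n$. Their starting points fill an interval, once each, and the interval increases to $\Z$ with $n$. This proves existence and uniqueness. The same argument for $(H_{k+j})_{j\ge1}$ shows that $\sigma^k_t(i)$, $Y^k_t(i)$ and the loads, computed for $H^{\le K}$, are eventually constant in $K$. The relations above pass to the limit. The limit is in $\cX$ because for each $b$ there is one thread with $p=0$, and it starts at a record.
\end{proof}

In particular $\eta^{H[\zeta,p]}$ has state $(\zeta,p)$ when $p$ is admissible for $\zeta(0):=(\zeta_k(0))_k$, since $y(0,0)=0$. The $k$-slot at $x$ at time $t$ is given the label $y_k(x,t)$; this lets us follow a slot in time. Uniqueness of threads has two consequences that we use constantly.

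\smallskip
\emph{Locality.} If $H'_k=H_k$ on $[y_k-\ell,y_k+\ell+1]$ for all $k$, where $y=y(x,t)$ is the thread of $H$, then $H'$ has the same thread and the same window at $(x,t)$.

\emph{Relabeling.} For an eventually constant integer sequence $(d_k)_{k\ge0}$, let
\begin{equation}\label{relabel}
H^d_k(i)=H_k(i-d_k)+\Delta d_k .
\end{equation}
Then $y$ is a thread of $H$ if and only if $y+d$ is a thread of $H^d$. So the state of $H^d$ at $(x+d_0,t)$ is the state of $H$ at $(x,t)$.
\smallskip

Finally, define the observable $\iota_k=(-1)^{\sum_j(j\wedge k)p_j}$. Any thread satisfies $y_k=x-kt-\sum_j(j\wedge k)\Delta y_j$. If $H=H[\zeta,p]$ comes from the state of $\eta$, then $\Delta y_j\equiv p_j+p_j(x,t)$ mod 2, and therefore
\begin{equation}\label{parity}
(-1)^{y_k(x,t)}\,\iota_k(\eta)=(-1)^{x+kt}\,\iota_k(\tau^xT^t\eta).
\end{equation}
This conservation law is the source of the alternating term in \eqref{intro}.

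\section{Random heights}\label{s3}

In this Section we compute the law of the state under the measures of FG, linearize the thread equation and estimate the cost of a relabeling.

\subsection{The invariant measures}

We always assume that $q_k\in[0,1)$ and
\begin{equation}\label{decay}
\textstyle\sum_kk^rq_k<\infty\quad\text{for every }r.
\end{equation}
Let $P$ be the law of independent variables $\zeta_k(i)$ with $P(\zeta_k(i)=n)=(1-q_k)q_k^n$, and let $m_k=q_k/(1-q_k)$ be their mean. By Borel-Cantelli, $H[\zeta,p]$ is a.s.\ a height array for every finitely supported $p$. Let $w_k=E_PZ_k$, where $Z_k$ is computed from $z=\zeta(0)$ with all signs $1$. This is the bounded solution of
\[
w_k=1+2\sum_{j>k}(j-k)m_jw_j,\qquad k\ge0.
\]
We use the following results of FG \cite[\S\S3--4]{FG}. Under the law $\hmu$ of the configuration with state $(\zeta,0)$, the excursions are i.i.d., and the position $R$ of the first positive record has mean $w_0$. The measure $\mu=\mu_q$ defined by $\mu(f)=w_0^{-1}\hmu\big(\sum_{0\le x<R}f\circ\tau^x\big)$ is invariant under $\tau$ and $T$, and has density $\lambda=\frac12(1-1/w_0)$. Bernoulli measures and stationary Markov chains with positive transition probabilities and density in $(0,\frac12)$ are of this form, with all $q_k>0$. They satisfy \eqref{decay}, because $R$ has exponential tails and the largest soliton of an excursion has size $k$ with probability $q_k\prod_{j>k}(1-q_j)$.

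Our results are expressed through the constants
\begin{gather}
v_k=\sum_{j=0}^{k-1}\frac{w_0}{w_jw_{j+1}},\qquad a_k=\frac{v_kw_k}{w_0},\qquad \chi_k=\frac{w_k}{w_0}\,m_k(1+m_k),\label{constants}\\
D_k=4\sum_{j\ge1}(v_{j\wedge k}w_j)^2\,\chi_j\,|v_k-v_j| .\label{Dk}
\end{gather}
The $v_k$ are the speeds of FNRW. We have $1/w_0\le v_{k+1}-v_k\le w_0$ and $D_k\le Ck$. If $q_1q_2>0$, then $\inf_kD_k>0$. We identify $\eta$ with its state and with $H=H[\zeta,p]$, and write $E$ for expectation under $\mu$.

\begin{lemma}[The state under $\mu$]\label{state}
a) The law of the state is
\[
w_0^{-1}P(d\zeta)\,\one\{p\text{ is admissible for }\zeta(0)\}.
\]

b) If $H$ has law $\mu$ and $c=(c_k)$ is a fixed finitely supported integer sequence, then the configuration defined by $H+c=(H_k+c_k)_k$ has law $\mu$.
\end{lemma}

\begin{proof}
For $b\in\Z$ and a finitely supported $u$, let $y=y^{b,u}(\zeta)$ be the solution of $\Delta y_k=H[\zeta,0]_k(y_k)+u_k$ that equals $b$ for large $k$. Then $y_k$ depends only on the levels above $k$, so $\zeta\mapsto\theta_y\zeta$ preserves $P$. Also $-y=y^{-b,-u}(\theta_y\zeta)$.

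a) Under $\hmu$, the boxes of $[0,R)$ are the starting points of the threads at time $0$ with $b=0$. These are the $y=y^{0,p}$ such that $p$ is admissible for $(\theta_y\zeta)(0)$. Sum over $p$ and change variables to $\theta_y\zeta$.

b) With $y=y^{b,p'-p+c}(\zeta)$, the mean of a function $f\ge0$ of the new state is
\[
\frac1{w_0}\sum_{p,p',b}E_P\Big[f(\theta_y\zeta,p')\,\one\{p'\text{ adm.\ for }(\theta_y\zeta)(0)\}\,\one\{y_0=0,\ p\text{ adm.\ for }\zeta(0)\}\Big].
\]
Change variables to $\zeta'=\theta_y\zeta$. The sum of the last indicator over $p$ and $b$ becomes the number of threads of $H[\zeta',p']-c$ at time $0$ that start at $0$. This number is one.
\end{proof}

So, under $\mu$, the entries $\zeta_k(i)$ with $i\ne0$ keep their law and are independent of $(\zeta(0),p)$. The law of $\zeta$ has density $Z/w_0$ with respect to $P$, and $Z$ has all moments. The origin is a $k$-slot with probability $w_k/w_0$.

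\subsection{Linearization}

Put
\[
M_j(i)=\tfrac12\big(H_j(i)-H_j(0)\big)-m_ji,\qquad \bar y_j=\frac{w_j}{w_0}(x-v_jt).
\]

\begin{lemma}[Collision identity]
For every height array and every $k$, the thread $y=y(x,t)$ satisfies
\begin{equation}\label{collision}
x-v_kt=\frac{w_0}{w_k}\,y_k+\sum_{j\ge1}v_{j\wedge k}w_j\big(2M_j(y_j)+H_j(0)+p_j(x,t)\big).
\end{equation}
\end{lemma}

\begin{proof}
Call $u_j$ the last bracket. Then \eqref{thread} reads $\Delta y_j-2m_jy_j=u_j$, and $u_j=-2m_jy_j$ for large $j$. The homogeneous equation has the solutions $w_k$ and $v_kw_k$, with Wronskian $w_0$. So $G(k,j)=v_{j\wedge k}w_jw_k/w_0$ is the bounded Green function of $-\Delta+2m$ that vanishes at $k=0$. By \eqref{decay}, $\bar y_k+kt$ is bounded. Hence $y-\bar y+Gu$ is a bounded solution of the homogeneous equation vanishing at $0$, and must be zero.
\end{proof}

Fix $\delta\in(0,\frac1{100})$. Given a scale $N$, put $K=\lfloor N^\delta\rfloor$. A quantity is \emph{negligible} if it is $O(N^{-A})$ for every $A$. We call $H$ \emph{regular} at scale $N$ if $H_j(0)=0$ for $j>K$, $\sum_jj|H_j(0)|\le N^{1/5}$, and
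\begin{equation}\label{regular}
|M_j(i)-M_j(i')|\le j^{-5}(N+|i|+|i'|)^\delta\,|i-i'|^{1/2}\quad\text{for all }j,i,i'.
\end{equation}
Define also
\begin{equation}\label{Xi}
\Xi_k(t)=2\sum_{j\ne k}v_{j\wedge k}w_j\,M_j\big(\lfloor(v_k-v_j)\,t\,w_j/w_0\rfloor\big).
\end{equation}
Under $P$ this is a sum of independent centered variables, with variance $D_kt+O(1)$.

\begin{lemma}[Regular arrays]\label{reg}
Under $\mu$, the probability that $H$ is not regular is negligible. If $H$ is any regular array, $N$ is large and $t+|x|\le2N$, then:

a) $|y_k(x,t)-\bar y_k|\le N^{1/2+2\delta}$ for all $k$.

b) If $|x-v_kt|\le N^{1/2+3\delta}$, then $x-v_kt=\frac{w_0}{w_k}y_k(x,t)+\Xi_k(t)+O(N^{1/4+3\delta})$.

c) $H$ and $H^{\le K}$ have the same thread and window at $(x,t)$.
\end{lemma}

\begin{proof}
By Rosenthal's inequality, $E_P|M_j(i)-M_j(i')|^r\le C_rq_j|i-i'|^{r/2}$ for $r\ge2$. A union bound shows that \eqref{regular} fails with negligible probability under $P$, hence under $\mu$. For large $N$, \eqref{regular} forces $\zeta_j(i)<1$, that is,
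\begin{equation}\label{empty}
\zeta_j(i)=0\quad\text{for }j>K,\ |i|\le j^2N.
\end{equation}
It also gives $\sum_jj^2\zeta_j(0)\le CN^\delta$. By \eqref{pbound}, the conditions on $H_j(0)=-p_j$ follow.

Now let $H$ be regular and $B=N+\sup_{j\ge1}|y_j|/j$, which is finite. By \eqref{regular} and \eqref{pbound}, $|M_j(y_j)|\le Cj^{-4}B^{1/2+\delta}$ and $\sum_jjp_j(x,t)\le CB^\delta$. Since $v_{j\wedge k}w_j\le Cj$, \eqref{collision} gives $\sup_k|y_k-\bar y_k|\le CB^{1/2+\delta}$. As $|\bar y_k|\le CkN$, we get $B\le CN+CB^{1/2+\delta}$, so $B\le CN$. This proves a). For b), use a) and \eqref{regular} to replace the arguments of $M_j$ in \eqref{collision} by those in \eqref{Xi}. Part c) follows from \eqref{empty} and locality.
\end{proof}

\begin{lemma}[Spatial sums]\label{sums}
The measure $\mu$ is ergodic under $\tau$. If $f$ has range $\ell$, $|f|\le1$ and $\Pi\subset\Z$ is finite, then $\big\|\sum_{x\in\Pi}(f\circ\tau^x-\mu(f))\big\|_{L^r(\mu)}\le C_{r,\ell}\,|\Pi|^{1/2}$ for every $r<\infty$.
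\end{lemma}

\begin{proof}
If $H[\zeta,0]$ is regular, then $\lim_ky_k(N,0)>0$ by Lemma \ref{reg}a, that is, $R\le N$. So $R$ has all moments. Each record is a $k$-slot for all $k$. Hence $f\circ\tau^x$ is a function of the $2\ell+1$ excursions around $x$ and of the position of $x$ in the central one. As $x$ varies, these data form a stationary, irreducible and aperiodic Markov chain on a countable set, whose return times have all moments. The strong mixing coefficients of such a chain decay faster than any power \cite{Bolt}. The bound is then Rosenthal's inequality for strongly mixing sequences \cite[\S1.4.1]{Douk}.
\end{proof}

\subsection{Smoothing}\label{smoothing}

Fix a range $\ell$, a set $\cK$ of levels, signs $\vs_j=\pm1$ and a large integer $n$. The \emph{far part} of $H$ is the family of restrictions of $H_j$ to $\{i:\vs_ji\ge n\}$, for $j\in\cK$.

Let $H^\circ$ be obtained from $H$ by setting every level to zero on $[-\ell,\ell+1]$ and keeping the other increments. Under $\mu$, $H^\circ$ is independent of $W$ and has law $\mu(\,\cdot\,|\,W=0)\le C\mu$. Beyond the window, on the side $\vs_j$,
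\begin{equation}\label{offset}
H_j=H^\circ_j+c_j(W),\qquad c_j(W):=\begin{cases}H_j(\ell+1)&\text{if }\vs_j=1,\\ H_j(-\ell)&\text{if }\vs_j=-1.\end{cases}
\end{equation}
If $H$ is regular, then $c(W)$ is supported in $[1,K]$ and $\sum_jj|c_j(W)|\le CN^\delta$.

Fix $k^*\in\cK$. For $\xi=(d,h)$, where $d$ is a bounded integer sequence and $h\in\Z$, put $|\xi|=\|d\|_\infty+|h|$. Let $Q_\xi$ be the law of the far part of $\big(H^\circ_j(\cdot-d_j)+2h\one\{j=k^*\}\big)_j$.

\begin{lemma}[Cost of shifting]\label{smooth}
Let $r\ge1$ and $|\xi_0|,\dots,|\xi_r|\le n/4r$. Assume that all the $h$'s vanish, or that $k^*\le2$ and $q_{k^*}>0$. Then
\[
\Big\|\sum_{S\subset\{1,\dots,r\}}(-1)^{|S|}\,Q_{\xi_0+\sum_{i\in S}\xi_i}\Big\|_{TV}\le C\prod_{i=1}^r\frac{|\xi_i|}{\sqrt n},
\]
where $C$ depends only on $q$, $\ell$ and $r$.
\end{lemma}

\begin{proof}
The increments of the far part have a law that does not depend on $\xi$, and they are independent of the values at the points $\vs_jn$. It suffices to consider these values. At level $j$ the value is $2h\one\{j=k^*\}$ plus $2\vs_j$ times a sum of $n-\ell-\one\{\vs_j=1\}-\vs_jd_j$ geometric variables.

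Let $\pi_u$ be the law of a sum of $u$ variables of level $j$. The ratio $\pi_{u+1}(s)/\pi_u(s)=(1-q_j)(u+s)/u$ has mean $1$ and variance $q_j/u$ under $\pi_u$. So $\|\pi_{u+1}-\pi_u\|_1\le\sqrt{q_j/u}$. For $j=k^*$, unimodality and the local limit theorem give $\|\pi_u-\pi_u(\cdot-1)\|_1\le C/\sqrt u$. Since $\sum_j\sqrt{q_j}<\infty$, the case $r=1$ follows.

In general, split the variables of each level into $r$ groups of at least $n/2r$ terms, and let $\xi_i$ act on the $i$-th group. The signed measure is then a convolution of $r$ first differences, and the norm is submultiplicative.
\end{proof}

\section{Space-time correlations}\label{s4}

In this Section we prove the main theorem. Let $f$ and $g$ be observables of range $\ell$ with $\mu(f)=\mu(g)=0$, and
\[
C_{f,g}(x,t)=E\big[f(\tau^xT^t\eta)\,g(\eta)\big].
\]
Let $\omega_k(i)=(\zeta_k(i+u))_{|u|\le\ell}$ be the \emph{pattern} of level $k$ around $i$, and $P_k(\omega)=P(\omega_k(0)=\omega)$. The projections of $f$ on the $k$-component are
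\[
f^+_k(\omega)=\frac{E[f\,\one\{\omega_k(0)=\omega\}]}{P_k(\omega)},\qquad
f^-_k(\omega)=\frac{E[f\,\iota_k\,\one\{\omega_k(0)=\omega\}]}{P_k(\omega)},
\]
and the \emph{amplitudes} are
\begin{equation}\label{amp}
A^\pm_k=\frac{w_0}{w_k}\sum_{|i|\le2\ell}(\pm1)^i\,\Cov_P\big(f^\pm_k(\omega_k(i)),\,g^\pm_k(\omega_k(0))\big).
\end{equation}
If $|f|,|g|\le1$, the bound on $Z$ gives $|f_k^\pm(\omega_k(0))|\le C(1+k\zeta_k(0))$, and so $|A^\pm_k|\le Ck^2q_k$. Let $\gamma_{k,t}$ be the Gaussian density with mean $v_kt$ and variance $D_kt$.

\begin{theorem}[Space-time correlations]\label{main}
Assume \eqref{decay} and $|f|,|g|\le1$. Let $\vep,A>0$ and $N=t+|x|$.

a) If $|x-v_kt|\ge N^{1/2+\vep}$ for all $k\le N^\vep$, then $|C_{f,g}(x,t)|\le CN^{-A}$.

b) If $q_1q_2>0$, then for all $x\in\Z$ and $t\ge1$,
\begin{equation}\label{formula}
\Big|C_{f,g}(x,t)-\sum_{k\ge1}\big(A^+_k+(-1)^{x+kt}A^-_k\big)\gamma_{k,t}(x)\Big|\le C\,t^{-2/3+\vep}.
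\end{equation}
The constants depend only on $q,\ell,\vep$ and $A$.
\end{theorem}

By truncation at height $N$, part a) extends to observables with all moments finite.

We prove a) in \S\ref{far} and b) in \S\ref{near}. We may assume that $N$ is large, and we take $\delta$ small in terms of $\vep$ and $\ell$. Write $F_x(H)=f(\tau^xT^t\eta^H)$. Given $\cK\subset[1,K]$, $\vs$ and $n$, define $\widetilde F_x(H)=F_x(H^{\le K})$ if the thread of $H^{\le K}$ at $(x,t)$ satisfies
\begin{equation}\label{isfar}
\vs_jy_j>n+\ell\quad\text{for all }j\in\cK,
\end{equation}
and $\widetilde F_x(H)=0$ otherwise. By locality, $\widetilde F_x$ depends only on the far part and on the levels in $[1,K]\setminus\cK$.

\subsection{Away from the rays}\label{far}

\begin{proof}[Proof of Theorem \ref{main}a]
It suffices to assume $|x-v_jt|\ge N^{1/2+3\delta}$ for all $j\le K$. Take $\cK=[1,K]$, $n=\lfloor N^{1/2}\rfloor$ and $\vs_j$ the sign of $x-v_jt$. By Lemma \ref{reg}, the thread of a regular array has $\vs_jy_j\ge3n$ for $j\in\cK$, and so $F_x=\widetilde F_x$ on regular arrays.

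Below, $c$ ranges over the sequences supported in $[1,K]$ with $\sum_jj|c_j|=O(N^\delta)$. We redefine $c(W)$ as $0$ on the negligible event that it is not of this kind. Put $\Phi(c)=E\widetilde F_x(H^\circ+c)$. By \eqref{offset}, for every function $g'$ of $W$ with $|g'|\le1$,
\begin{equation}\label{cond}
E\big[g'\,F_x(H+c)\big]=E\big[g'\,\Phi(c+c(W))\big]+\text{negligible}.
\end{equation}
Taking $g'=g$ and $c=0$, we see that it is enough to show that $\Phi$ is negligible.

Define $\mathcal P\Phi(c)=E\,\Phi(c+c(W))$. By Lemma \ref{state}b, the left side of \eqref{cond} vanishes for $g'=1$. So $\mathcal P\Phi$ is negligible, and $\Phi=(1-\mathcal P)^r\Phi+\text{negligible}$ for each fixed $r$.

Now $(1-\mathcal P)^r\Phi$ is an average of $r$-fold differences of $\Phi$, whose directions are independent copies of $c(W)$. Let $d(c)_j=\sum_l(l\wedge j)c_l$. This is linear in $c$, with $d_0=0$, $\Delta d=-c$ and $\|d\|_\infty=O(N^\delta)$. Relabeling $H^\circ+c$ by $d(c)$ gives $(H^\circ_j(\cdot-d_j))_j$, and preserves \eqref{isfar} when $H^\circ+c$ is regular. Hence
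\[
\Phi(c)=\int\widetilde F_x\,dQ_{(d(c),0)}+\text{negligible}.
\]
By Lemma \ref{smooth} the $r$-fold differences are $O(N^{r(\delta-1/4)})$, and $r$ is arbitrary.
\end{proof}

\subsection{Near a ray}\label{near}

Assume $q_1q_2>0$. In the sum in \eqref{formula}, the terms with $k>K$ are negligible in total, and so are those with $k\le K$ and $|x-v_kt|\ge N^{1/2+3\delta}$. In view of \S\ref{far}, it remains to treat a point $x_0$ with $|x_0-v_kt|<N^{1/2+3\delta}$ for some $k\le K$, where $N=t+|x_0|$. Then $N\le CN^\delta t$, and only the $k$-th term matters. We write $O^*(u)$ for $O(N^{C\delta}u)$, with $C$ depending only on $\ell$. All bounds are uniform in $k$ and $x_0$.

Let $I=\{x:|x-v_kt|\le N^{3/5}\}$. Take $\cK=[1,K]\setminus\{k\}$, $\vs_j$ the sign of $k-j$, and $n=\lfloor t/4w_0^2\rfloor$. For a regular array and $x\in I$, Lemma \ref{reg}a gives $\vs_jy_j\ge3n$ for $j\in\cK$. Let $k^*=1$ if $k\ge2$ and $k^*=2$ if $k=1$. In both cases $k^*\wedge k=1$.

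\begin{lemma}[Smoothness]\label{diff}
Let $\nabla u(x)=u(x+2)-u(x)$. For each $r$, $|\nabla^rC_{f,g}(x,t)|\le C_rt^{-r/2}$ whenever $x,x+2r\in I$.
\end{lemma}

\begin{proof}
Let $d_j=2(k^*\wedge j)-2$. Then $d_0=-2$, $d_k=0$ and $\Delta d_j=-2\one\{j=k^*\}$. For $0\le h\le r$ and regular $H$ we have $F_{x+2h}(H)=\widetilde F_x(H^{hd})$. This relabeling does not change level $k$. Given $W$ and $\zeta_k$, the far part of $H^{hd}-c(W)$ has law $Q_{h(d,-1)}$. Apply Lemma \ref{smooth}.
\end{proof}

We now estimate sums of $C_{f,g}$ over a progression $\Pi\subset I$ of step 2 with at most $\sqrt t$ points. For $B\subset\Z$ put
\[
\Sigma_B=\sum_{x\in\Pi}F_x\,\one\{y_k(x,t)\in B\}.
\]
For a pattern $\omega$ and a sign $s$, let $f^{\omega,s}=f\,\one\{\omega_k(0)=\omega,\ \iota_k=s\}$. Let $\cE$ be the event that $H$ is regular and
\[
\Big|\sum_{x\in\Pi'}\big(\psi(\tau^xT^t\eta)-\mu(\psi)\big)\Big|\le N^\delta|\Pi'|^{1/2}
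\]
for all progressions $\Pi'\subset I$ of step 1 or 2 and for the following $\psi$: the function $f$, the indicator that the origin is a $k$-slot, and the $f^{\omega,s}$ with entries of $\omega$ at most $N^{2\delta}$. By Lemma \ref{sums} and $T$-invariance, $\mu(\cE^c)$ is negligible. On $\cE$ the gaps between $k$-slots in $I$ are $O^*(1)$. Since $y_k$ is monotone in $x$, on $\cE$ we have
\begin{equation}\label{size}
\Sigma_{\{i\}}=O^*(1),\qquad\Sigma_B=O^*(t^{1/4})\quad\text{for every interval }B.
\end{equation}
Let $G=(W,\zeta_k)$. Call a value of $G$ \emph{good} if $\mu(\cE^c|G)\le N^{-2}$. The other values have negligible probability.

\begin{lemma}[Comparison]\label{compare}
Let $G,G'$ be good, $|i|,|i'|\le4t^{1/3}$, and let $B$ be an interval, possibly unbounded, containing $0$. Assume
\[
\omega_k(i+u)=\omega'_k(i'+u)\ \text{ for all }u\in B,\qquad(-1)^i\iota_k=(-1)^{i'}\iota'_k ,
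\]
where primes refer to $G'$. Then, with $L=1+|i|+|i'|$,
\[
E[\Sigma_{i+B}|G]-E[\Sigma_{i'+B}|G']=O^*(Lt^{-1/4}).
\]
If $B=\{0\}$, the difference is $O^*(Lt^{-1/2})$.
\end{lemma}

\begin{proof}
Let $H,H'$ have the two conditional laws. Put $c_j=c_j(W')-c_j(W)$ for $j\in\cK$, $c_k=H'_k(i')-H_k(i)$, and $c_j=0$ for $j>K$. Define
\[
d_j=-\sum_l(l\wedge j)c_l-2h\,(k^*\wedge j),
\]
with $h$ chosen so that $d_k=i'-i$. Since $c_l\equiv p_l+p'_l$ mod 2, the parity assumption says that $h$ is an integer. We have $d_0=0$, $\Delta d_j=c_j+2h\one\{j=k^*\}$ and $|(d,h)|=O^*(L)$.

By construction $H^d_k=H'_k$ on $[u-\ell,u+\ell+1]$ for every $u\in i'+B$. The far parts of $H^d-c(W')$ and $H'-c(W')$ have laws $Q_{(d,h)}$ and $Q_0$. By Lemma \ref{smooth} we can couple them so that they differ with probability $O^*(Lt^{-1/2})$.

Suppose they agree and $H,H'$ are regular, and let $x\in I$. The threads $y+d$ and $y'$ both satisfy \eqref{isfar}. By locality for the arrays truncated at $K$, $y_k\in i+B$ if and only if $y'_k\in i'+B$, and in that case the two windows at $(x,t)$ coincide. So the two sums are equal. If the coupling fails we use \eqref{size}, and outside $\cE$ the trivial bound $|\Pi|$.
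\end{proof}

\begin{lemma}[A tagged slot]\label{tagged}
For $|i|\le2\ell+1$, with an error $O^*(t^{-1/6})$ in $L^1(\mu)$,
\[
E[\Sigma_{\{i\}}|G]\approx\frac{w_0}{w_k}\sum_{x\in\Pi}\gamma_{k,t}(x)\Big(f^+_k(\omega_k(i))+(-1)^{x+kt+i}\,\iota_k\,f^-_k(\omega_k(i))\Big).
\]
\end{lemma}

\begin{proof}
Fix a good $G$ and put $\omega=\omega_k(i)$, $s=(-1)^i\iota_k$ and $\Lambda=2\lfloor t^{1/3}\rfloor$. Choose $G'$ according to $\mu$ and, independently, $i'$ uniformly in $(\Lambda,2\Lambda]$. Condition on $\omega'_k(i')=\omega$ and $(-1)^{i'}\iota_k'=s$, an event of probability $P_k(\omega)/2$. Average Lemma \ref{compare}, with $B=\{0\}$, over $(G',i')$. Using \eqref{parity} we get
\begin{equation}\label{average}
P_k(\omega)\,E[\Sigma_{\{i\}}|G]=\frac2\Lambda\,E\sum_{x\in\Pi\cap\cI}f^{\omega,s'}(\tau^xT^t\eta)+O^*(t^{-1/6}),
\end{equation}
where $\cI=\{x\in I:\Lambda<y_k(x,t)\le2\Lambda\}$ and $s'=(-1)^{x+kt}s$, which is constant on $\Pi$.

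On $\cE$, by Lemma \ref{reg}a, $\cI$ is an interval containing exactly $\Lambda$ $k$-slots. So its length is $\Lambda w_0/w_k+O^*(\Lambda^{1/2})$, and the sum in \eqref{average} equals $\mu(f^{\omega,s'})|\Pi\cap\cI|+O^*(\Lambda^{1/2})$. By Lemma \ref{reg}b, all points of $\cI$ are within $O^*(t^{1/3})$ of $v_kt+\Xi_k(t)$.

The entries $\zeta_j(0)$ contribute $O^*(1)$ to $\Xi_k(t)$. The other terms are independent, with total variance $D_kt+O(1)$ and total third absolute moment $O(kt)$. By the Berry-Esseen theorem, the probabilities that $\cI$ is contained in the convex hull of $\Pi$, and that it meets this hull, both equal $2\sum_{x\in\Pi}\gamma_{k,t}(x)+O^*(t^{-1/6})$. Hence \eqref{average} equals
\[
\frac{w_0}{w_k}\,2\mu(f^{\omega,s'})\sum_{x\in\Pi}\gamma_{k,t}(x)+O^*(t^{-1/6}).
\]
Since $2\mu(f^{\omega,s'})=P_k(\omega)\big(f_k^+(\omega)+s'f_k^-(\omega)\big)$, this is the claim with error $O^*(t^{-1/6})/P_k(\omega)$. Only $O^*(1)$ patterns occur for good $G$, and each has $\mu$-probability $O^*(P_k(\omega))$. So the error has mean $O^*(t^{-1/6})$. Values of $G$ that are not good contribute a negligible amount.
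\end{proof}

\begin{proof}[Proof of Theorem \ref{main}b]
Let $G$ be distributed according to $\mu$, and define $e\in\{0,1\}$ by $(-1)^e=\iota_k$. Construct $G'$ with $p'=0$, with $\zeta'_k(u+e)=\zeta_k(u)$ for $|u|>\ell$, and with fresh geometric variables in all other entries. Then $G'$ is independent of $W$ and is distributed according to $\hmu\le w_0\mu$. Apply Lemma \ref{compare} with $i=\pm(2\ell+1)$, $i'=i+e$ and $B=\pm[0,\infty)$, and add the two estimates. For good $G,G'$ this gives
\[
E[\Sigma_\Z|G]=E[\Sigma_\Z|G']+\sum_{|i|\le2\ell}\Big(E[\Sigma_{\{i\}}|G]-E[\Sigma_{\{i+e\}}|G']\Big)+O^*(t^{-1/4}).
\]
Multiply by $g(W)$ and take expectations. The left side gives $\sum_{x\in\Pi}C_{f,g}(x,t)$. The first term on the right gives zero, because $g$ is centered. For the other terms use Lemma \ref{tagged} and $(-1)^{i+e}\iota'_k=(-1)^i\iota_k$. The coefficient of $(w_0/w_k)\gamma_{k,t}(x)$ is the sum over $|i|\le2\ell$ of
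\[
E\Big[g\,\big(f_k^+(\omega_k(i))-E_Pf_k^+\big)\Big]+(-1)^{x+kt+i}\,E\Big[g\,\iota_k\big(f_k^-(\omega_k(i))-E_Pf_k^-\big)\Big].
\]
By the definition of $g_k^\pm$, these expectations are the covariances in \eqref{amp}. So the function $u(x)=C_{f,g}(x,t)-(A_k^++(-1)^{x+kt}A_k^-)\gamma_{k,t}(x)$ satisfies
\begin{equation}\label{weak}
\sum_{x\in\Pi}u(x)=O^*(t^{-1/6}).
\end{equation}

Let $m=\lfloor t^{1/2}N^{-\delta}\rfloor$ and $\mathcal Au(x)=m^{-1}\sum_{0\le h<m}u(x+2h)$. By \eqref{weak}, $\mathcal A^ju(x_0)=O^*(t^{-2/3})$ for each fixed $j\ge1$. Lemma \ref{diff} also holds for the Gaussian term, so $(1-\mathcal A)^ru(x_0)=O(m^rt^{-r/2})=O(N^{-r\delta})$. Take $r>1/\delta$ and expand the power. We get $u(x_0)=O^*(t^{-2/3})$, and $\delta$ is arbitrarily small.
\end{proof}

\subsection{Conserved quantities and balls}

\begin{corollary}[Hydrodynamic projection]\label{drude}
Under the assumptions of Theorem \ref{main}b, the sum over $x$ of the left side of \eqref{formula} is $O(t^{-1/6+\vep})$. In particular, for bounded continuous $\varphi$,
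\[
\lim_{t\to\infty}\sum_x\varphi(x/t)\,C_{f,g}(x,t)=\sum_kA_k^+\,\varphi(v_k).
\]
\end{corollary}

\begin{proof}
Only $O(t^{1/2+C\vep})$ points are not covered by part a); use b) for them. The alternating terms vanish in the limit.
\end{proof}

For general $f$, the projection $f_k^+$ need not be affine in $\zeta_k$. This reflects the fact that the number of occurrences of any pattern in a component is conserved, and not only the number of solitons. For the occupation variable the projections are affine.

\begin{corollary}[Product measures and Markov chains]
Assume \eqref{decay} and $q_1q_2>0$. Then \eqref{intro} holds uniformly in $x$. In particular it holds for Bernoulli measures and for Markov chains with positive transition probabilities, at every density in $(0,\frac12)$.
\end{corollary}

\begin{proof}
Take $f=g=\eta(0)-\lambda=\frac1{2w_0}-\frac12\iota_1$, which has range $0$. By Lemma \ref{state}a, $w_0f_k^\pm$ is a combination of two signed counts $Z_0$, with coefficients $\frac1{2w_0}$ and $-\frac12$, averaged over $z_j$ for $j\ne k$. By \eqref{count} these counts are affine in each $z_j$. So we set $z_j=m_j$ and compute the coefficient of $z_k$. It vanishes if $s_k=-1$. If $s_j=1$ for all $j\ge k$, the coefficient of $z_k$ in $(Z_{k-1},Z'_{k-1})$ is $2w_k(1,1)$.

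For $f_k^+$ the signs are all $1$ in the first count and all $-1$ in the second. In the first, the coefficient $u_j$ of $z_k$ in $Z_j$ solves $\Delta u_j=2m_ju_j$ for $j<k$, with $u_k=0$ and $u_{k-1}=2w_k$. Its Wronskian with $v_jw_j$ is constant, so $u_0=2v_kw_k^2$. Thus $f_k^+$ has slope $v_kw_k^2/w_0^2$, and $A_k^+=a_k^2\chi_k$.

For $f_k^-$ the signs are $(-1)^{j\wedge k}$ in the first count and $-(-1)^{j\wedge k}$ in the second. Only the first matters when $k$ is even, and only the second when $k$ is odd. Below level $k$ the signs then alternate, starting with $-1$, and \eqref{count} maps $(1,1)\mapsto(0,1)\mapsto(1,1)$. So the slope is $0$ for even $k$ and $-w_k/w_0$ for odd $k$. Thus $A_k^-=\chi_k\one\{k\text{ odd}\}$.
\end{proof}

\begin{remark}[A sum rule]\rm
For the Bernoulli measure put $z=\lambda/(1-\lambda)$. The explicit densities in \cite{KMP1} amount to $q_k=z^k(1-z)^2/(1-z^{k+1})^2$ and $w_k=(1+z^{k+1})/(1-z^{k+1})$. Then $\chi_k=w_0^{-2}(\phi_k-\phi_{k+2})$ with $\phi_k=z^k/(1-z^k)^2$, and
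\[
\sum_{k\text{ odd}}\chi_k=\lambda(1-\lambda).
\]
This is an independent check of the alternating term. If the carrier always drops the last ball it took, each ball jumps an odd distance, so $\sum_x(-1)^{x+t}\Cov(T^t\eta(x),\eta(0))$ keeps its initial value $\lambda(1-\lambda)$. Note also that $a_1=1-2\lambda<1$, which explains the negative values in the first peak.
\end{remark}

\section{The Green-Kubo formula}\label{s5}

In this Section we compute the diffusive part of the spreading of $S(x,t)=\Cov(T^t\eta(x),\eta(0))$. Write $\langle f,g\rangle=\sum_x\Cov(f\circ\tau^x,g)$. By Theorem \ref{main}a, the sum converges absolutely when $f$ and $g$ are time translates of observables with all moments. Let $J=J(0)$, and let $\cJ_t=\sum_{0\le s<t}J\circ T^s$ be the number of balls that cross the bond $(0,1)$ up to time $t$. Since $\cJ_t\circ\tau^{-1}-\cJ_t=T^t\eta(0)-\eta(0)$, summation by parts gives
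\[
\sum_xx^2\big(S(x,t)-S(x,0)\big)=\langle\cJ_t,\cJ_t\rangle=\sum_{0\le s,s'<t}\langle J\circ T^s,J\circ T^{s'}\rangle .
\]

\begin{theorem}[Drude weight and Onsager coefficient]\label{gk}
Assume \eqref{decay}. Then $\langle\cJ_t,\cJ_t\rangle=\mathsf Dt^2+\mathsf Lt+o(t)$, where
\[
\mathsf D=\sum_k\chi_k\,a_k^2v_k^2,\qquad\mathsf L=4\sum_{j<l}\chi_j\chi_l\,a_j^2w_l^2\,(v_l-v_j)^3<\infty .
\]
\end{theorem}

The value of $\mathsf D$ is the one predicted in \cite{KMP2}. The value of $\mathsf L$ is the formula of \cite{DBD}, with dressed scattering shift $2a_jw_l$. That diffusion comes from the terms of the current that are quadratic in the conserved quantities is an idea of Medenjak, De Nardis and Yoshimura \cite{MDY} and of Doyon \cite{Doyon}, who derived a lower bound from it. We show that in the BBS the linear and quadratic terms are the whole current.

Give the $j$-slot with label $i$ the \emph{charge} $\zeta_j(i)-m_j$, and define the \emph{normal mode}
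\[
e_j=(\zeta_j(0)-m_j)\,\one\{0\text{ is a $j$-slot}\}.
\]
By Proposition \ref{solve},
\begin{equation}\label{mode}
e_j(\tau^xT^t\eta)=M_j(y_j(x,t)+1)-M_j(y_j(x-1,t)+1).
\end{equation}
Let $\mu_j$ be $\mu$ conditioned on a $j$-slot at the origin. On that event let $X_j$ be the position of this slot at time $t$, and for $l\ne j$ put
\[
\Gamma_{jl}=M_l\big(y_l(X_j,t)+\one\{l>j\}\big)-M_l\big(\one\{l>j\}\big).
\]
At each time, order the slots of all levels by position, with the higher level first in case of a tie. Then $\Gamma_{jl}$ is the total charge of the $l$-slots that precede our slot at time $t$ and not at time $0$, minus that of the $l$-slots that do the opposite.

Write $f\simeq g$ if $f-g=\text{const}+u\circ\tau-u$ with $u\in L^2(\mu)$. We use mass transport in the following form. If $\psi_z$ is the mass sent from $0$ to $z$ and $\sum_z(1+|z|)\|\psi_z\|_2<\infty$, then the mass sent and the mass received are equivalent: $\sum_z\psi_z\simeq\sum_z\psi_z\circ\tau^{-z}$.

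\begin{lemma}[Decomposition of the current]\label{decomp}
There is an observable $u$ of range $0$ with all moments, not depending on $t$, such that
\[
\cJ_t\simeq t\bar J+\sum_je_jU_j+u\circ T^t-u,
\]
where
\[
\bar J=\sum_ja_jv_je_j,\qquad U_j=-2a_j\sum_{l>j}w_l(v_l-v_j)\Gamma_{jl}.
\]
Moreover $\bar J\circ T\simeq\bar J$.
\end{lemma}

\begin{proof}
Fix $t$. By Lemma \ref{reg}a, $X_j$ and the labels and initial positions of the $l$-slots counted in $\Gamma_{jl}$ have all moments bounded polynomially in $j$ and $l$. The moments of the charges decay faster than any power of the level. This justifies the rearrangements and transports below.

Subtract \eqref{collision} at $x=-1$ from \eqref{collision} at $x=0$, at time $0$, and let $k\to\infty$. The increment of $y_k$ tends to the indicator of a record, which is $1-2\eta(0)+J(0)-J(-1)$. With \eqref{mode} we get
\[
\eta(0)-\lambda=\sum_ja_je_j+u'-u'\circ\tau^{-1},\qquad u'=\frac J2+\sum_ja_j\Big(\frac{p_j}2-\zeta_j(0)\Big).
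\]
Let $\cJ^j_t=M_j(1)-M_j(y_j(0,t)+1)$ be the charge of the $j$-slots that cross the bond $(0,1)$. By \eqref{mode}, $\cJ^j_t\circ\tau^{-1}-\cJ^j_t=e_j\circ T^t-e_j$, which proves the last claim. It also shows that $\cJ_t-\sum_ja_j\cJ_t^j+u'\circ T^t-u'$ is $\tau$-invariant, hence constant. Let each slot send its charge to every bond it crosses. This gives $\cJ^j_t\simeq e_jX_j$.

Now subtract \eqref{collision} at $(0,0)$ from \eqref{collision} at $(X_j,t)$, with $k=j$. In both cases $y_j=0$, so
\[
X_j=v_jt+2\sum_{l\ne j}v_{j\wedge l}w_l\Gamma_{jl}+u_j(\tau^{X_j}T^t\eta)-u_j(\eta),
\]
where $u_j=\sum_lv_{j\wedge l}w_l\big(p_l-2\one\{l>j\}(\zeta_l(0)-m_l)\big)$. A slot keeps its charge, so transport from its initial to its final position gives $e_j\,u_j(\tau^{X_j}T^t\eta)\simeq(e_ju_j)\circ T^t$. When two slots exchange their order, the product of their charges appears with opposite signs in the sums attached to the two slots. So $e_l\Gamma_{lj}\simeq-e_j\Gamma_{jl}$.

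Multiply the last display by $a_je_j$ and sum over $j$. For $j<l$ the total coefficient of $e_j\Gamma_{jl}$ is $2v_j(a_jw_l-a_lw_j)=-2a_jw_l(v_l-v_j)$. The lemma follows with $u=\sum_ja_je_ju_j-u'$.
\end{proof}

Consider the seminorm $\|f\|_*^2=\limsup_nn^{-1}\Var\big(\sum_{x=1}^nf\circ\tau^x\big)$. It is $T$-invariant, it respects $\simeq$, and $\|f\|_*^2=\langle f,f\rangle$ when the covariances are summable.

\begin{lemma}[Orthogonality of the levels]\label{orth}
We have $\|\sum_je_jU_j\|_*^2=\sum_j\chi_j\,\mu_j(U_j^2)$ and $\|\bar J\|_*^2=\mathsf D$.
\end{lemma}

\begin{proof}
Let $U_j(i)$ be the value of $U_j$ for the configuration seen from the $j$-slot with label $i$. It depends only on the levels above $j$, because the part $(y_l)_{l\ge j}$ of a thread with $y_j=i$ is the thread of $(H_l)_{l>j}$ that starts at $i$. The law of the configuration seen from that slot has a density with respect to $\mu_j$, proportional to a gap between consecutive $j$-slots, and thus bounded in $L^2$. So $\sup_i\|U_j(i)\|_r$ grows at most polynomially in $j$, for each $r$. Now
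\[
\sum_{x=1}^n(e_jU_j)\circ\tau^x=\sum_{i=1}^{y_j(n,0)}(\zeta_j(i)-m_j)\,U_j(i).
\]
Given the levels above $j$, the summands are independent and centered. Outside an event of negligible probability, $|y_j(n,0)-n_j|\le n^{2/3}$ for all $j$, where $n_j=\lfloor nw_j/w_0\rfloor$. By Doob's inequality, replacing $y_j(n,0)$ by $n_j$ changes the sum over $j$ by $O(n^{1/3})$ in $L^2$.

After this replacement all the terms are centered and orthogonal. Indeed, if $j\le j'$ and $(j,i)\ne(j',i')$, then $\zeta_j(i)$ is independent of the other three factors. So the variance divided by $n$ is $\sum_jm_j(1+m_j)\,n^{-1}\sum_{i=1}^{n_j}EU_j(i)^2$. By the ergodic theorem and the moment bounds it converges to $\sum_j\chi_j\mu_j(U_j^2)$. The same proof applies with the constants $a_jv_j$ in place of $U_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gk}]
Let $N_*$ be the first scale $N\ge C_0jt$ at which $H$ is regular, with $C_0$ a large constant. By Lemma \ref{reg}, its mean under $\mu_j$ is $O(jt)$. Lemma \ref{reg}a and the monotonicity of $y_j$ give $X_j=v_jt+O(N_*^{1/2+2\delta})$. Using Lemma \ref{reg}a again, and \eqref{regular},
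\[
\Gamma_{jl}=M_l\big(\lfloor(v_j-v_l)\,t\,w_l/w_0\rfloor\big)+O(l^{-4}N_*^{1/3}),\qquad l>j.
\]
Under $\mu_j$ the main terms are independent and centered, with variances $\chi_l(v_l-v_j)t+O(q_l)$. Therefore
\[
t^{-1}\mu_j(U_j^2)\longrightarrow4a_j^2\sum_{l>j}w_l^2\chi_l(v_l-v_j)^3,
\]
and the left side is bounded by a power of $j$, uniformly in $t$. Since $\|u\circ T^t-u\|_*\le2\|u\|_*<\infty$, Lemmas \ref{decomp} and \ref{orth} give $\|\cJ_t-t\bar J\|_*^2=\mathsf Lt+o(t)$.

As $\bar J\circ T\simeq\bar J$, we have $\langle\bar J,\cJ_t-t\bar J\rangle=t\langle\bar J,J-\bar J\rangle$. By Cauchy-Schwarz the left side is $O(\sqrt t)$, so both sides vanish. Hence $\|\cJ_t\|_*^2=t^2\|\bar J\|_*^2+\|\cJ_t-t\bar J\|_*^2$.
\end{proof}

\section{Fronts and fluctuation fields}\label{s6}

In this Section we show that the constants $D_k$ also govern the fronts out of equilibrium and the fluctuation fields at diffusive times.

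\subsection{Domain walls}

Let $q^L$ and $q^R$ satisfy \eqref{decay}; zero values are allowed. A \emph{domain wall} is a random configuration with a distinguished excursion such that, given this excursion and its position, the other excursions are independent, distributed as under $\hmu_{q^L}$ on its left and as under $\hmu_{q^R}$ on its right. An example is the product measure with density $\lambda^L\in[0,\frac12)$ on $x\le0$ and $\lambda^R\in[0,\frac12)$ on $x>0$, where we distinguish the excursion that follows the last record in $(-\infty,0]$.

For $k\ge0$ let $q^{[k]}_j=q^R_j$ if $j\le k$ and $q^{[k]}_j=q^L_j$ if $j>k$. Let $\mathcal N$ be the standard Gaussian distribution function.

\begin{theorem}[Diffusive fronts]\label{wall}
Let $\eta$ be a domain wall and $k\ge1$. Compute $v_k$ and $D_k$ from $q^{[k]}$, and assume $D_k>0$. If $u\in\mathbb R$ and $x_t=\lfloor v_kt+u\sqrt{D_kt}\rfloor$, then the law of $\tau^{x_t}T^t\eta$ converges weakly to
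\[
\big(1-\mathcal N(u)\big)\,\mu_{q^{[k-1]}}+\mathcal N(u)\,\mu_{q^{[k]}} .
\]
\end{theorem}

The mean of $\eta(0)$ gives the error function profile of \cite{KMP1}. The theorem says more: inside a front the local law is a mixture of the two neighboring equilibria.

\begin{proof}
First, $v_k$ and $D_k$ do not depend on $q_k$. Indeed, under $\hmu_q$ the position at time $t$ of the $k$-slot with label $0$ is the starting point of the thread with $y_k=0$ and $p_1=\dots=p_k=0$, which does not involve $\zeta_k$. By Lemma \ref{reg}, this position is asymptotically Gaussian with mean $v_kt$ and variance $D_kt$. So $q^{[k-1]}$ and $q^{[k]}$ give the same constants.

Let $f$ be a local function. Condition on the distinguished excursion and its position. A translation adds a constant to $H_1$, by \eqref{relabel}. So $\eta=\eta^H$ for an array whose entries outside some window $[-\ell,\ell]$ are independent geometric variables, with parameters $q^L$ on the left and $q^R$ on the right. Take $\ell$ larger than the range of $f$, and condition also on the entries in the window.

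Build an array $H^+=H^\circ+c$, where $c$ is fixed and $H^\circ$ is as in \S\ref{smoothing} for the parameters $q^{[k]}$, which agrees with $H$ to the right of the window for $j\le k$ and to the left of it for $j>k$. Build $H^-$ in the same way with $k-1$ in place of $k$. Let $y^\pm$ be their threads at $(x_t,t)$, and $\Omega^\pm=\{\pm y^\pm_k>2\ell+1\}$. By Lemma \ref{reg}a, with probability tending to one, every $y_j^\pm$ with $j\ne k$ is at distance at least a constant times $t$ from the window, on the side where $H^\pm_j=H_j$. Then, by locality, on $\Omega^\pm$ the arrays $H$ and $H^\pm$ have the same thread and window. In particular $\Omega^+$ and $\Omega^-$ are asymptotically disjoint. By Lemma \ref{reg}b, $y_k^\pm/\sqrt t$ has a nondegenerate Gaussian limit, and the probabilities of $\Omega^+$ and $\Omega^-$ tend to $\mathcal N(u)$ and $1-\mathcal N(u)$.

It remains to show that $E[F_{x_t}(H^+)\one_{\Omega^+}]\to0$ when $f$ is centered for $\mu_{q^{[k]}}$; the case of $H^-$ is the same. Let $l$ be the lowest level with $q^{[k]}_l>0$, and fix $h\ge1$. The levels below $l$ are constant. So adding $2h$ to $H^+_l$ is the relabeling by $d_j=2h\max\{l-j,0\}$. It translates the configuration by $2lh$, and changes $y_k^+$ by a bounded amount. On the other hand, as in Lemma \ref{smooth}, $H^+_l$ and $H^+_l+2h$ can be coupled to agree outside $[-t^{1/4},t^{1/4}]$ with probability tending to one, while $|y_l^+|/t^{1/4}\to\infty$ in probability. By locality,
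\[
E[F_{x_t}(H^+)\one_{\Omega^+}]=E[F_{x_t-2lh}(H^+)\one_{\Omega^+}]+o(1).
\]
Average over $1\le h\le m$. By Lemma \ref{state}b the law of $T^t\eta^{H^+}$ is at most $C\mu_{q^{[k]}}$, so Lemma \ref{sums} bounds the average by $Cm^{-1/2}$. Let $t\to\infty$ and then $m\to\infty$.
\end{proof}

\subsection{Normal modes at diffusive times}

For $\varphi\in C^1_c(\mathbb R)$, $s\ge0$ and $t=\lfloor n^2s\rfloor$, define
\[
\cY^n_k(\varphi,s)=\frac1{\sqrt n}\sum_x\varphi\Big(\frac{x-v_kt}n\Big)\,e_k(\tau^xT^t\eta).
\]
This is the fluctuation field of the number of $k$-solitons minus $m_k$ times the number of $k$-slots. Let $\beta_j,\beta'_j$, $j\ge1$, be independent standard two-sided Brownian motions, and
\[
B_k(s)=2\sum_{j\ne k}v_{j\wedge k}w_j\sqrt{\chi_j}\;\beta_j\big((v_k-v_j)s\big).
\]
The $B_k$ are jointly Gaussian, and each is a Brownian motion with variance $D_ks$.

\begin{theorem}[Fluctuation fields]\label{field}
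Assume \eqref{decay}. Under $\mu$, jointly for any finite number of triples $(k,\varphi,s)$, $\cY^n_k(\varphi,s)$ converges in law to
\[
\cY_k(\varphi,s)=\sqrt{\chi_k}\int\varphi\big(u+B_k(s)\big)\,d\beta'_k(u).
\]
In particular, in the sense of distributions, $d\cY_k=\frac12D_k\,\partial_u^2\cY_k\,ds-\partial_u\cY_k\,dB_k$.
\end{theorem}

Up to the sign of $B_k$, this is the equation proposed in \cite{OSS} by analogy with \cite{FO}.

\begin{proof}
By \eqref{mode} and summation by parts,
\[
\cY^n_k(\varphi,s)=-\int\varphi'(u)\,n^{-1/2}M_k\big(y_k(\lfloor v_kt+nu\rfloor,t)+1\big)\,du .
\]
Apply Lemma \ref{reg}b with $N$ of order $n^2$. The argument of $M_k$ is $(w_k/w_0)(nu-\Xi_k(t))+o(n)$, in probability, uniformly for bounded $u$. By Donsker's theorem, the processes
\[
n^{-1}M_j(\lfloor n^2uw_j/w_0\rfloor)\quad\text{and}\quad n^{-1/2}M_j(\lfloor nuw_j/w_0\rfloor),\qquad j\ge1,
\]
converge jointly, locally uniformly in $u$, to $\sqrt{\chi_j}\beta_j(u)$ and $\sqrt{\chi_j}\beta'_j(u)$. The two families are independent in the limit, because on a compact set the second depends on $O(n)$ entries, whose contribution to the first tends to zero. The tail of the series \eqref{Xi}, divided by $n$, is uniformly small in $L^2$. So $\Xi_k(t)/n\to B_k(s)$ jointly with these processes. The integral converges to $-\sqrt{\chi_k}\int\varphi'(u)\beta'_k(u-B_k(s))\,du=\cY_k(\varphi,s)$. The equation follows from It\^o's formula.
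\end{proof}

\end{document}
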